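\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs,fullpage,float}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{rems}[defi]{Remarks}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\QQ}{\mathscr{Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\vP}{\vec{\Phi}}
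\newcommand{\vS}{\vec{\Psi}}
\newcommand{\X}{\vec{X}}
\newcommand{\n}{\vec{n}}
\renewcommand{\Re}{\operatorname{Re}}
\title{Classification of the Bubbles of Willmore Immersions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the bubbles of sequences of Willmore immersions in $\R^3$ with bounded energy and non-degenerating conformal class. Up to M\"obius transformations, they are exactly the complete branched minimal spheres of finite total curvature which have no flux and whose ends and branch points have odd multiplicity. Any finite family of them occurs in a single sequence, on any given Riemann surface. If the conformal class may degenerate, every complete minimal surface of finite total curvature occurs, and we compute the exact genus that it requires. In particular, the second residue of a weak limit can take all of its possible values.
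\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Sigma$ be a closed, connected, oriented surface. The Willmore energy of an immersion $\vP:\Sigma\to\R^3$, with induced metric $g$ and mean curvature $H$, is
\[
W(\vP)=\int_\Sigma H^2\,d\mathrm{vol}_g .
\]
It is invariant under M\"obius transformations, so it is also defined for immersions into $S^3=\R^3\cup\{\infty\}$. Its critical points are the Willmore immersions. To understand their moduli space, one needs to know how it fails to be compact. Bernard and Rivi\`ere \cite{quanta} proved that a sequence of Willmore immersions with bounded energy and bounded conformal class splits into a branched weak limit and finitely many branched spheres, the bubbles. Degenerating conformal classes were studied later in \cite{laurain,lyz}. These results leave open the question of which surfaces really appear in the limit.

Several necessary conditions are known. Extending Bryant's classification \cite{bryant} (see also \cite{lamm}), Michelat and Rivi\`ere \cite{classification} showed that bubbles are M\"obius images of minimal surfaces without flux. In \cite{MR} they proposed a further restriction, the bound $r\le\theta_0-2$ on the second residue $r$ at a branch point of multiplicity $\theta_0\geq 2$, and they expected that $r$ should in fact vanish. This would discard most of the remaining candidates. Marque \cite{marque} proved such a bound for the weak limit when the bubbling is simple and minimal. He also found an explicit sequence of Willmore spheres with an Enneper bubble, a surface that \cite{MR} had excluded. To our knowledge, no general sufficient condition was known.

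In this paper we give a necessary and sufficient condition. We first fix the terminology.

\begin{defi}
Let $\Sigma'$ be a closed Riemann surface. A \emph{branched immersion} is a continuous map $\vS:\Sigma'\to S^3$ which is a smooth conformal immersion of finite total curvature outside a finite set, and which satisfies at each point $p$, in a complex chart centred at $p$ and in a stereographic chart of $S^3$,
\begin{equation}\label{branch}
\partial_z\vS=z^{\theta_0-1}\big(\vec A_0+o(1)\big),\qquad \vec A_0\in\C^3\setminus\{0\}.
\end{equation}
The integer $\theta_0=\theta_0(p)\ge1$ is the \emph{multiplicity} of $p$.
\end{defi}

\begin{defi}\label{deflimit}
Let $\vP_k:\Sigma\to S^3$ be Willmore immersions with $\sup_kW(\vP_k)<\infty$. A branched immersion $\vS:\Sigma'\to S^3$ is a \emph{limit} of this sequence if there are a finite set $F\subset\Sigma'$ outside which $\vS$ is a smooth immersion, open sets $U_k$ exhausting $\Sigma'\setminus F$, orientation preserving embeddings $f_k:U_k\to\Sigma$ and M\"obius transformations $\Xi_k$ such that
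\[
\Xi_k\circ\vP_k\circ f_k\longrightarrow\vS\qquad\text{in }C^\infty_{\mathrm{loc}}(\Sigma'\setminus F).
\]
The sequence is \emph{non-degenerate} if the induced complex structures $c_k$ converge smoothly to some $c$, and if it has a limit with $\Sigma'=(\Sigma,c)$ and $f_k=\mathrm{id}$. This limit is the \emph{weak limit}. A \emph{bubble} of a non-degenerate sequence is a limit with $\Sigma'=S^2=\C\cup\{\infty\}$ and $f_k(z)=\psi_k(a_k+\rho_kz)$. Here $a_k,\rho_k\to0$, and the $\psi_k$ are $c_k$-holomorphic charts, defined on the unit disk, which converge smoothly to a chart of $\Sigma$.
\end{defi}

By \cite{quanta,beriviere}, a sequence with bounded energy whose conformal classes stay in a compact set has a subsequence which is non-degenerate after reparametrisation. The spheres in its energy identity are bubbles in the above sense.

\begin{defi}\label{defmin}
By a \emph{minimal surface} on $\Sigma'$ we mean a non-constant, weakly conformal, harmonic map $\X$ from the complement of a finite set to $\R^3$, such that $\partial\X$ is meromorphic on $\Sigma'$. These are the complete branched minimal surfaces of finite total curvature \cite{osserman}. Such a map extends to a branched immersion $\Sigma'\to S^3$, and we have
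\[
\theta_0(p)=\big|1+\ord_p\partial\X\big|.
\]
We let $\Flux(p)=\oint\ast\,d\X$, the integral being taken on a small circle around $p$.

A point $p$ is a \emph{defect} if $\Flux(p)\ne0$ or if $\theta_0(p)$ is even. A finite set of points is \emph{balanced} if its fluxes add up to zero and it contains an even number of points of even multiplicity.
\end{defi}

Our main result is the following classification.

\begin{main}\label{ta}
Let $\Sigma$ be a closed oriented surface. A branched immersion $\vS:S^2\to S^3$ is a bubble of some non-degenerate sequence of Willmore immersions of $\Sigma$ if and only if it is a M\"obius image of a minimal sphere without defect.
\end{main}

The ``only if'' part is essentially contained in \cite{classification}, apart from the parity of the multiplicities, which is noticed in \cite{MR} for a single bubble. We include a short proof. The converse is the new part, and it holds in a stronger form: the complex structure, a minimal weak limit and any finite list of bubbles can all be prescribed independently.

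\begin{main}\label{tb}
Let $\Sigma$ be a closed Riemann surface. Let $\X_0$ be a minimal surface without defect on $\Sigma$, and let $\X_1,\dots,\X_l$ ($l\ge0$) be minimal spheres without defect. Then there is a non-degenerate sequence of conformal Willmore immersions $\vP_k:\Sigma\to S^3$, of constant energy, whose weak limit is $\X_0$ and which has $\X_1,\dots,\X_l$ among its bubbles.

Conversely, a minimal surface which is the weak limit of a non-degenerate sequence has no defect.
\end{main}

When the conformal class degenerates, defects can be joined to each other by handles. The set of all defects of a minimal surface $\X$ is balanced (see Section \ref{sec2}). We may therefore define
\[
\delta(\X)=\min\sum_{B}(\#B-1),
\]
where the minimum is taken over the partitions of the set of defects into balanced subsets $B$. If there is no defect, then $\delta(\X)=0$.

\begin{main}\label{tc}
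A minimal surface $\X$ of genus $g'$ is a limit of a sequence of Willmore immersions of genus $g$ with bounded energy if and only if
\[
g\ge g'+\delta(\X).
\]
\end{main}

Thus every complete minimal surface of finite total curvature arises from closed Willmore surfaces of fixed genus and bounded energy. For tori, we obtain the list of all spherical limits with no hypothesis on the conformal class.

\begin{main}\label{td}
A branched immersion $S^2\to S^3$ is a limit of a sequence of Willmore tori with bounded energy if and only if it is a M\"obius image of a minimal sphere with at most two defects.
\end{main}

Recall from \cite{beriviere} that at a branch point of multiplicity $\theta_0\ge2$, the mean curvature vector has a leading term $\Re(\vec C_0z^{-m})$, and that the \emph{second residue} is $r=\max\{m,0\}\le\theta_0-1$.

\begin{maincor}\label{te}
For every odd $\theta_0\ge3$ and every $r\in\{0,\dots,\theta_0-1\}$, some weak limit of Willmore spheres with bounded energy has a branch point of multiplicity $\theta_0$ and second residue $r$.
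\end{maincor}

In particular, the bound $r\le\theta_0-2$ stated in \cite[Theorem A]{MR} cannot hold without a further hypothesis, such as the one made in \cite{marque}. Figure \ref{figure} applies Theorems \ref{ta} and \ref{tc} to the twelve families of non-planar minimal spheres of total curvature greater than $-12\pi$ \cite{lopez}. Exactly five of them are bubbles of non-degenerate sequences, and all twelve are limits.

\begin{figure}[H]
\centering
\begin{tabular}{|l|c|c|c|c|c|}
\hline
Minimal surface & Flux & Multiplicities & Allowed in \cite{MR} & Bubble & Least genus\\
\hline
Catenoid & Yes & $1,1$ & No & No & $1$\\
Enneper surface & No & $3$ & No & Yes & $0$\\
Trinoid & Yes & $1,1,1$ & No & No & $\le2$\\
L\'opez I & No & $5$ & No & Yes & $0$\\
L\'opez II & No & $5$ & Yes & Yes & $0$\\
L\'opez III, IV, V & Yes & $2,2$ & No & No & $1$\\
L\'opez VI, VII & Yes & $1,3$ & No & No & $1$\\
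L\'opez VIII, IX & No & $1,3$ & Yes & Yes & $0$\\
\hline
\end{tabular}
\caption{The numbering, the fluxes and the multiplicities are those of \cite[Figure 1]{MR}.}\label{figure}
\end{figure}

\begin{rems}
(1) Branched covers of a plane are minimal surfaces in the sense of Definition \ref{defmin}. Hence a branched cover of a round sphere by $S^2$ is a bubble exactly when all of its local degrees are odd.

(2) Our sequences have further bubbles besides the prescribed ones. Their energy is bounded in terms of the genus and of the multiplicities of the ends of the prescribed surfaces, but we do not find its least possible value.

(3) We do not classify the weak limits whose Bryant quartic is non-zero, and we only work in codimension one.
\end{rems}

We now describe the proof. We approximate a minimal surface by minimal surfaces with embedded planar ends, which are smooth Willmore immersions in $S^3$. The difficulty is to keep the number of ends, that is, the energy, bounded as the error tends to zero. Approximation theorems of Runge type \cite{afl,al} do not control this number, and planar ends are rigid: spheres with $2$, $3$, $5$ or $7$ such ends do not exist \cite{bryant2}. We proceed by first making the singularities worse. Each of them is replaced by an end of large but fixed multiplicity, with small generic leading coefficients. A \emph{complex} inversion turns such an end into a branch point, which is easy to remove locally. The large multiplicity provides enough free parameters to make this local operation global.

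Several ingredients are borrowed. The spinor representation is that of Kusner and Schmitt \cite{ks}, and the action of the complex conformal group on null curves was used by Bryant \cite{bryant2}. Correcting periods by adding poles is standard in \cite{pirola,afl,al}, and the opening of nodes in Weierstrass data goes back to Traizet \cite{traizet}. The idea of attaching extra components to remove the obstructions to a deformation is that of Koll\'ar, Miyaoka and Mori \cite{kmm}.

\section{Null forms and uniform control of their periods}\label{sec2}

Let $\Sym$ be the space of complex symmetric $2\times2$ matrices. The linear isomorphism
\[
\iota:\Sym\to\C^3,\qquad\iota(M)=\big(M_{11}-M_{22},\ i(M_{11}+M_{22}),\ 2M_{12}\big)
\]
satisfies $\langle\iota(M),\iota(M)\rangle=-4\det M$. We let $\Pi=\Re\iota:\Sym\to\R^3$.

Let $\Sigma$ be a closed Riemann surface of genus $g$, with canonical bundle $K$. A \emph{null form} is a non-zero meromorphic $1$-form $\omega$ with values in $\Sym$ such that $\det\omega=0$. Its order at a point is the least order of its entries. We denote by $d(\omega)$ the degree of its polar divisor, and by $Z(\omega)$ the set of its zeros and poles, so that $\#Z(\omega)\le2g-2+2d(\omega)$. We say that $\omega$ is \emph{planar} if it is the product of a scalar form and a constant matrix.

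A null form is \emph{minimal} if $\Pi\oint\omega=0$ on every closed curve which avoids the poles. The formula $\X=\Pi\int\omega$ identifies minimal forms with minimal surfaces modulo translations. The defects are the points where $\omega$ has a non-zero residue or an odd order. A minimal form always has a pole, by the maximum principle.

We say that a minimal form is \emph{of Bryant type} if it has no zeros and all its poles are double poles without residue. If there are $n$ such poles, then by \cite{bryant}
\begin{equation}\label{bryanttype}
\X:\Sigma\to S^3\ \text{ is a smooth conformal Willmore immersion, and }\ W(\X)=4\pi n .
\end{equation}

Let $D$ be the set of points where a null form $\omega$ has odd order. As a section of $K(D)\otimes\Sym$, the form $\omega$ has even order everywhere. It is therefore locally equal to $ss^T$, for a meromorphic column vector $s$ which is unique up to sign. These signs define a line bundle $\Sp$ with $\Sp\otimes\Sp\simeq K(D)$, and a pair $s=(s_1,s_2)^T$ of meromorphic sections of $\Sp$, such that
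\[
\omega=ss^T .
\]
In particular $\#D$ is even. Together with the residue theorem, this shows that the set of all defects is balanced. The form $\omega$ is planar if and only if $s_1$ and $s_2$ are linearly dependent over $\C$.

The point of the next lemma is that $N$ depends only on discrete data.

\begin{lemma}\label{periods}
Let $\omega$ be a non-planar null form. Let $Z$ be a non-empty finite set containing its poles, and let $A\subset\Sigma\setminus Z$ be finite, possibly empty. There is an integer $N$, bounded in terms of $g$, $d(\omega)$, $\#Z$ and $\#A$, with the following property. Every element of $\Hom(H_1(\Sigma\setminus Z,A),\Sym)$ is given by the periods of $\varphi\,\omega$, for some meromorphic function $\varphi$ whose poles lie in $Z$ and have order at most $N$.
\end{lemma}

\begin{proof}
Write $(\omega_{11},\omega_{12},\omega_{22})=(1,G,G^2)\,\eta_0$, where $G$ is a non-constant meromorphic function. The total number $\mu$ of zeros and poles of $\eta_0$, $G$ and $dG$, counted with multiplicity, is bounded in terms of $g$ and $d(\omega)$. Let $R$ be the union of $A$ and of those zeros and poles which are not in $Z$, and let $\nu=6\mu+3$.

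We claim that every $\lambda\in\Hom(H_1(\Sigma\setminus Z,A),\C)$ is given by the periods of a form $\alpha$ which vanishes to order $\nu$ on $R$ and has poles of bounded order, on $Z$ only. By Riemann--Roch, for $n=2g+2$ the space $H^0(K(nZ))/dH^0(\mathcal O((n-1)Z))$ has dimension $2g-1+\#Z$. It injects into $H^1(\Sigma\setminus Z,\C)$, which has the same dimension. We can therefore obtain the correct absolute periods. By Riemann--Roch again, there is a function $u$ with poles of bounded order on $Z$ and with arbitrary jets of order $\nu$ on $R$. Adding $du$ corrects the relative periods and the vanishing on $R$. This proves the claim.

Choose in this way forms $\alpha_0,\alpha_1,\alpha_2$ having the periods required of the three entries of $\varphi\,\omega$. As in Weierstrass' integral-free formula, set
\[
v=\frac{G^2\alpha_0-2G\alpha_1+\alpha_2}{2\,dG},\qquad
u_0=\frac{dv+G\alpha_0-\alpha_1}{dG},\qquad
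u_1=Gu_0-v,\qquad u_2=G(u_1-v),
\]
and let $\eta=\alpha_0+du_0$ and $\varphi=\eta/\eta_0$. We compute
\begin{align*}
G\eta&=G\alpha_0+d(Gu_0)-u_0\,dG=\alpha_1+du_1,\\
G^2\eta&=G\alpha_1+d(Gu_1)-u_1\,dG=du_2+2v\,dG+2G\alpha_1-G^2\alpha_0=\alpha_2+du_2 .
\end{align*}
The functions $u_0,u_1,u_2,\varphi$ are holomorphic outside $Z\cup R$, and their order at any point is at least $\min_i\ord\alpha_i-6\mu-2$. Hence they vanish on $R$, and in particular on $A$, and their poles on $Z$ have bounded order. The entries $\eta,G\eta,G^2\eta$ of $\varphi\,\omega$ thus have the same periods as $\alpha_0,\alpha_1,\alpha_2$.
\end{proof}

Note that $\varphi\,\omega=hs^T+sh^T$ with $h=\varphi s/2$. Lemma \ref{periods} therefore says that the map sending $s$ to the periods of $ss^T$ is a submersion, once poles of order large enough are allowed. The planar case reduces to the non-planar one.

\begin{lemma}\label{planar}
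Let $\omega$ be a planar minimal form and $Z=Z(\omega)$. Then $\omega$ is the locally uniform limit on $\Sigma\setminus Z$ of non-planar minimal forms $\omega_\varepsilon$ with $Z(\omega_\varepsilon)\subset Z$. They have the same periods on $\Sigma\setminus Z$ and the same points of odd order as $\omega$, and $d(\omega_\varepsilon)$ is bounded in terms of $g$ and $d(\omega)$.
\end{lemma}

\begin{proof}
Write $s=s_0v$ with $v\in\C^2$, and let $b$ be the rank of $H_1(\Sigma\setminus Z)$. The space $H^0(\Sp((2b+2)Z))$ has dimension at least $2b+2$, so it has a subspace of dimension $2b+1$ which does not contain $s_0$. On this subspace, the $2b$ homogeneous equations $\oint s_0s_*=\oint s_*^2=0$ have a non-zero solution $s_*$. Choose $v'\in\C^2$ independent of $v$, and let $\omega_\varepsilon=s_\varepsilon s_\varepsilon^T$ with $s_\varepsilon=s_0v+\varepsilon s_*v'$.
\end{proof}

\section{Removal of the singularities: case of one minimal surface}\label{sec3}

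\begin{theorem}\label{smoothing}
Let $\omega$ be a minimal form without defect on a closed Riemann surface $\Sigma$ of genus $g$. Then $\omega$ is the locally uniform limit on $\Sigma\setminus Z(\omega)$ of forms of Bryant type on $\Sigma$, whose number of poles is bounded in terms of $g$ and $d(\omega)$ only.
\end{theorem}

\begin{proof}
By Lemma \ref{planar} and a diagonal argument, we may assume that $\omega$ is not planar. Let $Z=Z(\omega)$, and write $\omega=ss^T$, where now $\Sp\otimes\Sp\simeq K$. Near each $p\in Z$ we use a coordinate $z$ centred at $p$, and we trivialise $\Sp$ by a section whose square is $dz$.

\textbf{Step 1. Reduction to generic ends of large multiplicity.}
For an integer $N$, let
\[
V=H^0(\Sp(NZ))^2,\qquad V'=H^0(\Sp((N-2)Z))^2,
\]
and let $\PP:V\to\Hom(H_1(\Sigma\setminus Z),\Sym)$ send $e$ to the periods of $ee^T$. By Lemma \ref{periods}, we can choose $N\ge6$, bounded in terms of $g$ and $d(\omega)$, such that $s\in V'$, such that $d\PP_s$ is surjective on $V'$, and such that $H^1(\Sp((N-2)Z))=0$. It follows that $H^1(\Sp(NZ))=0$ as well.

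Near $p\in Z$, write $s=z^{n_p}(v_p+O(z))$ with $v_p\ne0$. Choose independent vectors $a_p,b_p\in\C^2$ such that $a_p$ is not parallel to $v_p$. As $H^1(\Sp((N-2)Z))=0$, there is $h\in V$ with
\[
h=a_pz^{-N}+b_pz^{1-N}+O(z^{2-N})\qquad\text{at every }p\in Z .
\]
The implicit function theorem gives $h_\varepsilon\in V'$ with $h_\varepsilon=O(\varepsilon)$ such that $s_\varepsilon=s+\varepsilon h+h_\varepsilon$ satisfies $\PP(s_\varepsilon)=\PP(s)$. Uniformly in $\varepsilon$, we have near $p$
\[
s_\varepsilon=z^{n_p}\big(v_p+O(z)\big)+\varepsilon z^{-N}\big(a_p+O(z)\big).
\]
Since $v_p$ and $a_p$ are independent, $s_\varepsilon$ has no zero in a fixed punctured neighbourhood of $p$. Hence, for small $\varepsilon\neq0$, it has no zero on $\Sigma\setminus Z$.

We will approximate each $s_\varepsilon s_\varepsilon^T$ by forms of Bryant type with exactly $(4N-4)\#Z$ poles, which proves the theorem by a diagonal argument. Replacing $s$ by $s_\varepsilon$, we may thus assume the following.
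\begin{itemize}
\item[(i)] The pair $s\in V$ has no zero on $\Sigma\setminus Z$, and $\omega=ss^T$ is minimal and has no residue.
\item[(ii)] At each $p\in Z$, the coefficients of $z^{-N}$ and $z^{1-N}$ in $s$ are linearly independent.
\item[(iii)] The map $d\PP_s$ is surjective on $V$.
\end{itemize}

\textbf{Step 2. Complex inversion at an end.}
Fix $p\in Z$, and let $x$ be a primitive of $\omega$ near $p$. It is meromorphic, as there is no residue, and $x=O(z^{1-2N})$. By (ii), there is a basis of $\C^2$ in which $s_1\sim z^{-N}$ and $s_2\sim z^{1-N}$. In this basis
\[
\det x\sim\left(\frac1{(2N-1)(2N-3)}-\frac1{(2N-2)^2}\right)z^{4-4N},
\]
and the coefficient is not zero. Therefore
\begin{equation}\label{inversion}
y=-x^{-1}=O(z^{2N-3})\qquad\text{and}\qquad\sigma=-ys=O(z^{N-3})
\end{equation}
are holomorphic and vanish at $0$. The function $\det y$ has a zero of order exactly $4N-4$, and $dy=x^{-1}\,dx\,x^{-1}=\sigma\sigma^Tdz$.

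Rescale the coordinates so that the disks $\{|z|\le1\}$ are disjoint, and so that $y$ is holomorphic and invertible on $0<|z|\le1$. Let $\mathbb D$ be the unit disk, let $C_p=\{1/2<|z|<1\}$, and let $\mathcal H$ denote spaces of bounded holomorphic functions. For $(c,\tilde\sigma)$ close to $(0,\sigma)$ in $\Sym\times\mathcal H(\mathbb D)^2$, define
\begin{equation}\label{local}
\tilde y=c+\int_0^z\tilde\sigma\tilde\sigma^Tdz,\qquad
\Lambda_p(c,\tilde\sigma)=-\tilde y^{-1}\tilde\sigma\in\mathcal H(C_p)^2 .
\end{equation}
The map $\Lambda_p$ is holomorphic and $\Lambda_p(0,\sigma)=s$. Its values automatically give exact forms, since
\begin{equation}\label{exact}
\Lambda_p\Lambda_p^T\,dz=d\big(-\tilde y^{-1}\big).
\end{equation}
Its differential at $(0,\sigma)$ is
\begin{equation}\label{dlambda}
d\Lambda_p(\dot c,\dot\sigma)=-y^{-1}(\dot ys+\dot\sigma),\qquad
\dot y=\dot c+\int_0^z(\dot\sigma\sigma^T+\sigma\dot\sigma^T)\,dz .
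\end{equation}
For $h\in\mathcal H(C_p)^2$, let
\[
R_p(h)=\oint_{|z|=3/4}(hs^T+sh^T)\,dz\in\Sym .
\]
The key fact is that the image of $d\Lambda_p$ contains all the variations with a pole of order at most $N$ which create no residue.

\emph{Claim. If $z^Nh\in\mathcal H(\mathbb D)^2$ and $R_p(h)=0$, then $h=d\Lambda_p(0,\dot\sigma)$ for some $\dot\sigma\in\mathcal H(\mathbb D)^2$ with $\dot\sigma(0)=0$.}

Indeed, let $\dot x=O(z^{1-2N})$ be a meromorphic primitive of $hs^T+sh^T$, and set
\[
\dot y=y\dot xy,\qquad\dot\sigma=-\dot ys-yh .
\]
By \eqref{inversion}, $\dot y=O(z^{2N-5})$ and $\dot\sigma=O(z^{N-5})$. As $N\ge6$, both are holomorphic and vanish at $0$. We have $\dot\sigma=y\dot x\sigma-yh$ and $\sigma^T=-s^Ty$, so that
\[
\dot\sigma\sigma^Tdz=y\dot x\,dy+y\,hs^Ty\,dz .
\]
Adding the transpose gives $(\dot\sigma\sigma^T+\sigma\dot\sigma^T)\,dz=d\dot y$. The claim now follows from \eqref{dlambda}.

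\textbf{Step 3. Global matching.}
We write $y_p,\sigma_p$ for the data of Step 2 at $p$. Let $\Sigma_0$ be the complement of the closed disks $\{|z|\le1/2\}$, and let $\mathcal E$ be the Banach space of pairs of bounded holomorphic sections of $\Sp$ on $\Sigma_0$. Choose cycles $\gamma_1,\dots,\gamma_{2g}$ in $\Sigma_0$ which form a basis of $H_1(\Sigma)$.

The matching conditions are not independent, because of Stokes' theorem, so we add three auxiliary unknowns. Fix $p_0\in Z$. The map $R_{p_0}$ is surjective: otherwise a non-zero $M\in\Sym$ would satisfy $\oint h^TMs\,dz=0$ for all $h$, so that $Ms=0$, which contradicts (ii). Let $\mathcal M\subset\mathcal H(C_{p_0})^2$ be a subspace on which $R_{p_0}$ is an isomorphism. For $m\in\mathcal M$, let $m_{p_0}=m$, and let $m_p=0$ for $p\neq p_0$.

For $e\in\mathcal E$, $m\in\mathcal M$ and $(c_p,\tilde\sigma_p)$ as in \eqref{local}, consider the holomorphic map
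\[
\mathcal G\big(e,(c_p,\tilde\sigma_p)_p,m\big)=
\left(\big(e|_{C_p}-\Lambda_p(c_p,\tilde\sigma_p)-m_p\big)_p,\ \Big(\oint_{\gamma_i}ee^T\Big)_i,\ \big(c_p,\tilde\sigma_p(0)\big)_p\right).
\]
At the point $(s,(0,\sigma_p)_p,0)$ it takes the value $(0,(\oint_{\gamma_i}\omega)_i,0)$. We show that its differential at this point is surjective.

Let $((n_p),(\lambda_i),(\dot c_p,\dot\zeta_p))$ be an element of the target. By subtracting the image of the variation given by the $\dot c_p$ and the constants $\dot\sigma_p\equiv\dot\zeta_p$, we may assume that its last component vanishes. By subtracting the image of a suitable element of $\mathcal M$, we may also assume that $\sum_pR_p(n_p)=0$. As $H^1(\Sp(NZ))=0$, we can solve the Cousin problem
\[
n_p=\dot e-h_p\quad\text{on }C_p,\qquad\dot e\in\mathcal E,\qquad z^Nh_p\in\mathcal H(\mathbb D)^2 .
\]
Stokes' theorem on $\Sigma_0$ gives $\sum_pR_p(\dot e)=0$, and hence $\sum_pR_p(h_p)=0$. The group $H_1(\Sigma\setminus Z)$ is generated by the $\gamma_i$ and the circles around the points of $Z$, and the only relation is that these circles add up to zero. By (iii), we can therefore add the same element of $V$ to $\dot e$ and to all the $h_p$ so as to obtain
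\[
R_p(h_p)=0\quad\text{for all }p,\qquad\oint_{\gamma_i}(\dot es^T+s\dot e^T)=\lambda_i\quad\text{for all }i .
\]
The Claim then gives $h_p=d\Lambda_p(0,\dot\sigma_p)$ with $\dot\sigma_p(0)=0$, and surjectivity follows.

The kernel of the differential is finite dimensional. Indeed, $R_p\circ d\Lambda_p=0$ by \eqref{exact}, so Stokes' theorem shows that an element of the kernel has $\dot m=0$. By \eqref{dlambda}, $\dot e$ then extends meromorphically to $\Sigma$ with poles of order less than $3N$. Furthermore, $\dot e$ determines $\dot\sigma_p=-\dot y_ps-y_p\dot e$ up to finitely many constants, because $y_p^{-1}\dot y_py_p^{-1}$ is a primitive of $\dot es^T+s\dot e^T$.

The kernel is thus complemented, and $\mathcal G$ has a local holomorphic right inverse. For small $\xi=(c_p,\zeta_p)_p\in(\Sym\times\C^2)^Z$, we obtain a holomorphic family $(e^\xi,(c_p,\sigma_p^\xi)_p,m^\xi)$ through the base point, on which $\mathcal G$ takes the value $(0,(\oint_{\gamma_i}\omega)_i,\xi)$.

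We check that $m^\xi=0$. By \eqref{exact}, the form $e^\xi(e^\xi)^T$ has no period on $C_p$ for $p\ne p_0$. By Stokes' theorem it has none on $C_{p_0}$ either. Write $e^\xi=\Lambda_{p_0}+m^\xi$ on $C_{p_0}$ and use \eqref{exact} again. Since $\Lambda_{p_0}\to s$ and $m^\xi\to0$ as $\xi\to0$, we find
\[
0=R_{p_0}(m^\xi)+o(|m^\xi|).
\]
Hence $m^\xi=0$ for small $\xi$.

Consequently $e^\xi$ extends meromorphically to each disk as $-(y_p^\xi)^{-1}\sigma_p^\xi$, where $y_p^\xi$ is given by \eqref{local}. The null form $\omega^\xi=e^\xi(e^\xi)^T$ is exact on each disk and has the same periods as $\omega$ on the $\gamma_i$. It is therefore minimal and has no residue. As $\xi\to0$, it converges to $\omega$ locally uniformly on $\Sigma\setminus Z$.

\textbf{Step 4. Generic members of the family.}
There is $\rho>0$ such that, for small $\xi$, each map
\[
(\xi,z)\longmapsto\big(y_p^\xi(z),\sigma_p^\xi(z)\big)\in\Sym\times\C^2
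\]
is a submersion on $\{|z|<\rho\}$, because it equals $(c_p,\zeta_p)$ at $z=0$. On this region, the sets $\{\sigma_p^\xi(z)=0\}$ and $\{y_p^\xi(z)=0\}$ have complex codimension $2$ and $3$, so their projections to the space of parameters $\xi$ have measure zero. Outside the second set, the equation $\det y_p^\xi(z)=0$ defines a smooth hypersurface, and we apply Sard's theorem to its projection. We conclude that for almost every small $\xi$, the map $\sigma_p^\xi$ has no zero in $\{|z|<\rho\}$, and all the zeros of $\det y_p^\xi$ there are simple. By Rouch\'e's theorem there are $4N-4$ of them.

For small $\xi$, neither $\sigma_p^\xi$ nor $\det y_p^\xi$ vanishes on $\{\rho\le|z|<1\}$, and $e^\xi$ does not vanish on $\Sigma_0$, by (i). For almost every small $\xi$, the form $\omega^\xi$ therefore has no zeros, and its local primitives $-(y_p^\xi)^{-1}$ have simple poles. Thus $\omega^\xi$ is of Bryant type, with exactly $(4N-4)\#Z$ poles. This concludes the proof.
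\end{proof}

\section{Removal of the singularities: general case}\label{sec4}

We now glue several minimal surfaces together so that their defects cancel. The glued surface may have branch points and ends of odd multiplicity, since Theorem \ref{smoothing} removes them afterwards.

Let $\omega_0,\dots,\omega_l$ be minimal forms on closed Riemann surfaces $\Sigma_0,\dots,\Sigma_l$, of genera $g_0,\dots,g_l$. For each $j$, let $A_j\subset\Sigma_j$ be a non-empty finite set containing the defects, and let $Z_j=A_j\cup Z(\omega_j)$. Let $\mathscr B$ be a partition of $A=\bigsqcup_jA_j$ into balanced sets. We form a graph $\Gamma$ whose vertices are the surfaces $\Sigma_j$ and the blocks $B\in\mathscr B$, and in which each $a\in A_j\cap B$ is an edge from $\Sigma_j$ to $B$. We assume that $\Gamma$ is connected.

For each block $B$, take a Riemann sphere $\mathbb P_B$ with affine coordinate $\zeta$. Choose points $q_a\in\C$, for $a\in B$, at mutual distances larger than $2$, and let $z_a=\zeta-q_a$. On $\Sigma_j$, choose any coordinates $w_a$ centred at the points $a\in A_j$, such that the disks $\{|w_a|\le1\}$ are disjoint and contain no other point of $Z_j$.

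Given small numbers $t_a\neq0$, remove the disks $\{|w_a|\le|t_a|\}$ and $\{|z_a|\le|t_a|\}$, and identify the remaining parts of the unit disks by the relations $z_aw_a=t_a$. We call the result a \emph{plumbing}. It is a closed connected Riemann surface of genus $\sum_jg_j+b_1(\Gamma)$.

\begin{theorem}\label{gluing}
There is a sequence of plumbings $\Sigma^k$, with $t_a\to0$ for all $a$, and there are minimal forms $\omega^k$ without defect on $\Sigma^k$, such that $d(\omega^k)$ is bounded and $\omega^k\to\omega_j$ locally uniformly on $\Sigma_j\setminus Z_j$ for all $j$.
\end{theorem}

\begin{proof}
All the integers chosen below are bounded in terms of $\#A$, the $g_j$ and the $d(\omega_j)$. By Lemma \ref{planar} and a diagonal argument, we may therefore assume that no $\omega_j$ is planar.

\textbf{Step 1. Data on the surfaces $\Sigma_j$.}
Write $\omega_j=s_js_j^T$ with $\Sp_j\otimes\Sp_j\simeq K(D_j)$, where $D_j\subset A_j$. By Lemma \ref{periods}, there is $N\ge1$ such that the following holds for all $j$. The pair $s_j$ belongs to $V_j=H^0(\Sp_j(NZ_j))^2$, the period map $V_j\to\Hom(H_1(\Sigma_j\setminus Z_j),\Sym)$ is a submersion at $s_j$, and $H^1(\Sp_j(NZ_j))=0$.

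Let $L_j=\Sp_j(NZ_j+A_j)$. Set $m_a=2N+2$ if $a\in D_j$, and $m_a=2N+1$ if $a\in A_j\setminus D_j$. On $\{|w_a|<1\}$, the bundle $L_j$ has a frame $e_a$ whose square is $w_a^{-m_a}dw_a/w_a$.

\textbf{Step 2. Data on the spheres $\mathbb P_B$.}
Let
\[
\beta_B=\prod_{a\in B}(\zeta-q_a)^{m_a-1}\,d\zeta .
\]
Since $B$ is balanced, $\beta_B$ has even order at infinity. There is a pair $P_B$ of linearly independent polynomials, vanishing at all the $q_a$, such that
\[
\int_{q_a}^{q_{a'}}P_BP_B^T\beta_B=0\qquad\text{for all }a,a'\in B .
\]
Indeed, as in the proof of Lemma \ref{planar}, we choose the two polynomials one after the other. Each must satisfy a fixed finite number of homogeneous equations, in a space of arbitrarily large dimension.

Let $V_B$ be the space of pairs of polynomials of degree at most $N'$ which vanish at the $q_a$. We apply Lemma \ref{periods} to the null form $P_BP_B^T\beta_B$, with $\{\infty\}$ as the set of poles and $\{q_a\}_{a\in B}$ as the set of marked points. For $N'\geq\#B$ large enough, $P_B$ belongs to $V_B$, and the map
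\begin{equation}\label{relative}
V_B\to\Hom\big(H_1(\C,\{q_a\}_{a\in B}),\Sym\big),\qquad P\mapsto\int PP^T\beta_B
\end{equation}
is a submersion at $P_B$.

Let $L_B=\mathcal O(N'\infty)$, and define the product of two of its sections $P_1,P_2$ to be the form $P_1P_2\beta_B$. On $\{|z_a|<1\}$, the bundle $L_B$ has a frame $e_a'$ whose square is $-z_a^{m_a}dz_a/z_a$.

\textbf{Step 3. Opening of the nodes.}
Let $M=(2N+1)(2N+2)$. For small $t\in\C$, set $t_a=t^{M/m_a}$ and $\tau=t^M$. The corresponding plumbings $\Sigma^t$ form a proper flat family over a disk. Its central fibre $\Sigma^0$ is the nodal curve in which each $a$ is identified with $q_a$. The identifications $e_a=e_a'$ glue the bundles $L_j$ and $L_B$ into a line bundle $\mathcal L$ on the total space of the family.

On the necks we have $-z_a^{m_a}dz_a/z_a=\tau\,w_a^{-m_a}dw_a/w_a$. For $t\ne0$, a pair $f$ of holomorphic sections of $\mathcal L$ on $\Sigma^t$ therefore defines a global meromorphic form with values in $\Sym$,
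\[
\Omega(f)=ff^T\ \text{ on the }\mathbb P_B,\qquad\Omega(f)=\tau\,ff^T\ \text{ on the }\Sigma_j .
\]
If $f\neq0$, this is a null form. Its poles lie in the sets $Z_j\setminus A_j$ and at the points $\infty\in\mathbb P_B$, and their orders are bounded. At every point of $\Sigma^t$, the square of a local frame of $\mathcal L$ has even order. Hence $\Omega(f)$ has even order everywhere.

Let $V=\bigoplus_jV_j\oplus\bigoplus_BV_B$. This is the space of pairs of sections of $\mathcal L$ on $\Sigma^0$ which vanish at the nodes. On each component of $\Sigma^0$, the bundle $\mathcal L$ twisted by minus the nodes has vanishing $H^1$, so that $H^1(\Sigma^0,\mathcal L)=0$. By Grauert's direct image theorem \cite{grauert} and Nakayama's lemma, every section of $\mathcal L$ on $\Sigma^0$ extends holomorphically to a neighbourhood of $\Sigma^0$. Extending a basis, we obtain for each $u\in V$ a pair $f(t,u)$ on $\Sigma^t$, which is linear in $u$ and satisfies $f(0,u)=u$.

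\textbf{Step 4. The period problem.}
From now on $t$ is real and non-negative. Choose a basis of each $H_1(\Sigma_j\setminus Z_j)$, made of cycles outside the disks $\{|w_a|<1/2\}$. Choose also a basis of $H_1(\Gamma)$, and lift it to closed curves $\gamma^t$ in $\Sigma^t$. We take these curves to consist of fixed paths in $\Sigma_j\setminus Z_j$ between points $w_a=1/2$, fixed paths in $\mathbb P_B\setminus\{\infty\}$ between points $z_a=1/2$, and segments $z_a\in[2t_a,1/2]$ in the necks.

For $t>0$ and $f=f(t,u)$, let $\PP(t,u)$ be the list of the periods of $\tau^{-1}\Omega(f)$ on the cycles of the $\Sigma_j\setminus Z_j$ and of the periods of $\Omega(f)$ on the curves $\gamma^t$. This is a quadratic map of $u$, and its coefficients extend continuously to $t=0$. This is clear for the periods of the first kind. For those of the second kind, the parts of $\gamma^t$ in the $\Sigma_j$ contribute $O(\tau)$. In the necks, $f$ is bounded in the frame $e'_a$, so we may apply dominated convergence. At $t=0$, the period on $\gamma^t$ thus becomes the sum of the integrals $\int_{q_a}^{q_{a'}}PP^T\beta_B$ along the corresponding cycle of $\Gamma$, where the $P$ are the components of $u$ in the $V_B$.

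Let $u_0=((s_j)_j,(P_B)_B)$. Then $\PP(0,u_0)$ consists of the periods of the $\omega_j$, followed by zeros. The differential of $\PP(0,\cdot)$ at $u_0$ is block diagonal. It is surjective by Step 1 and \eqref{relative}, because the natural map $H_1(\Gamma)\to\bigoplus_BH_1(\C,\{q_a\}_{a\in B})$ is injective. The implicit function theorem with a continuous parameter now gives $u(t)\to u_0$ such that $\PP(t,u(t))=\PP(0,u_0)$.

Let $\omega^t=\tau^{-1}\Omega(f(t,u(t)))$. It has the same periods as $\omega_j$ on $\Sigma_j\setminus Z_j$, and it has no period on the curves $\gamma^t$. Its residues on $Z_j\setminus A_j$ vanish, because these points are not defects. Its residue at $\infty\in\mathbb P_B$ equals the sum of the residues of the $\omega_j$ at the points of $B$, which vanishes because $B$ is balanced. The cycles that we have considered, together with small circles around the poles, generate the first homology of the complement of the poles in $\Sigma^t$. Hence $\omega^t$ is minimal and has no defect. It converges to $\omega_j$ on $\Sigma_j\setminus Z_j$ as $t\to0$.
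\end{proof}

\begin{cor}\label{corglue}
There are plumbings $\Sigma^k$ with $t_a\to0$, and conformal Willmore immersions $\vP_k:\Sigma^k\to S^3$ of constant energy, with the following property. For each $j$, suitable translates of $\vP_k$ converge to $\X_j=\Pi\int\omega_j$ in $C^\infty_{\mathrm{loc}}(\Sigma_j\setminus Z_j)$.
\end{cor}

\begin{proof}
Apply Theorem \ref{smoothing} to each form $\omega^k$ of Theorem \ref{gluing}. A compact subset of $\Sigma_j\setminus Z_j$ does not meet $Z(\omega^k)$ for large $k$. A diagonal argument therefore gives forms of Bryant type which converge to each $\omega_j$ and have a bounded number of poles. This number is constant along a subsequence, and we conclude by \eqref{bryanttype}.
\end{proof}

\section{Necessary conditions}\label{sec5}

We use the following facts from \cite{bryant}. The conformal Gauss map of an immersion $\vP$ with unit normal $\n$ is
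\[
Y=(Y_0,\vec Y,Y_4)=\big(H,\ H\vP+\n,\ H|\vP|^2+2\langle\vP,\n\rangle\big).
\]
M\"obius transformations act linearly on $Y$, preserving the form $|\vec Y|^2-Y_0Y_4$. In particular, $Y$ is smooth on the whole surface when $\vP$ is an immersion into $S^3$.

If $\vP$ is Willmore, then $\Delta Y$ is parallel to $Y$, so the form
\[
J=\ast\big(Y_4\,d\vec Y-\vec Y\,dY_4\big)
\]
is closed. Moreover, Bryant's quartic differential $\QQ_{\vP}=\langle\partial_z^2Y,\partial_z^2Y\rangle\,dz^4$ is holomorphic and M\"obius invariant. If it vanishes on a connected surface, then this surface is either totally umbilic or has a constant dual. In both cases, $H=0$ after a M\"obius transformation.

\begin{lemma}\label{quartic}
A limit $\vS$ with $\QQ_{\vS}=0$ is a M\"obius image of a minimal surface.
\end{lemma}

\begin{proof}
After a M\"obius transformation, $\vS$ is harmonic outside $F\cup\vS^{-1}(\infty)$. By \eqref{branch}, this set is finite, and near each of its points $|\vS|=O(|z|^{-\theta_0})$. Hence $\partial\vS$ is meromorphic.
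\end{proof}

Suppose now that a minimal surface $\X$ on $\Sigma'$ is a limit of $\vP_k:\Sigma\to S^3$. We replace $\vP_k$ by $\Xi_k\circ\vP_k$, and we enlarge $F$ so that it contains the zeros and poles of $\partial\X$. Let $U$ be the complement in $\Sigma'$ of small disjoint closed disks around the points of $F$. For large $k$, the components of $\Sigma\setminus f_k(U)$ are compact surfaces whose boundary circles correspond to the points of $F$. They define a partition of $F$, which is independent of $k$ along a subsequence.

\begin{lemma}\label{balanced}
Each block of this partition is balanced.
\end{lemma}

\begin{proof}
Let $E_k$ be the component corresponding to a block $B$.

\textbf{Step 1. The flux.} By Stokes' theorem, $\int_{\partial E_k}J=0$ for $\vP_k$. The convergence is smooth near the boundary circles, so the periods of $J$ for $\X$ around the points of $B$ add up to zero. For $\X$ we have $\vec Y=\n$ and $Y_4=2\langle\X,\n\rangle$, so that
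\[
Y_4\,d\vec Y-\vec Y\,dY_4=2\,\X\times(d\n\times\n).
\]
As $\X$ is minimal, $d\n\times\n=\pm\ast d\n$, and we also have $d\X\times\n=\pm\ast d\X$. Therefore, with signs that do not depend on the circle,
\[
\oint J=\pm2\oint\X\times d\n=\mp2\oint d\X\times\n=\pm2\Flux .
\]
The fluxes in $B$ thus add up to zero.

\textbf{Step 2. The parity.} Project stereographically from a point which lies neither on $\X$ nor on any of the $\vP_k$. Along the image of a boundary circle, the unit tangent, the conormal and the normal form a loop in $SO(3)$. By \eqref{branch} and the convergence, the class of this loop in $H_1(SO(3))=\mathbb Z/2$ is $\theta_0(p)$ modulo $2$, for the circle around $p$.

On the other hand, $E_k$ carries a nowhere vanishing tangent vector field. Together with the normal of $\vP_k$, it defines a map $E_k\to SO(3)$, whose boundary loops add up to zero in homology. By the Poincar\'e--Hopf theorem, the total rotation of the boundary tangent with respect to this vector field is $\pm\chi(E_k)$ turns. Hence
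\[
\sum_{p\in B}\theta_0(p)\equiv\chi(E_k)\equiv\#B\pmod2 ,
\]
so $B$ contains an even number of points of even multiplicity.
\end{proof}

\section{Proof of the main theorems}\label{sec6}

We first note that every closed Riemann surface $\Sigma$ carries a minimal surface without defect. Let $\Sp\otimes\Sp\simeq K$ and $p\in\Sigma$. In $H^0(\Sp((2g+1)p))$, which has dimension at least $2g+1$, the $2g$ homogeneous equations $\oint s_0^2=0$ have a non-zero solution. We take $s=(s_0,0)^T$.

\begin{proof}[Proof of Theorem \ref{tb}]
We apply Corollary \ref{corglue} with $\Sigma_0=\Sigma$, with one point $a_j$ in each $A_j$, and with a single block $B$. This block is balanced, as there is no defect. For $j\ge1$, we take $a_j=\infty$ and $w_{a_j}=R/z$, where $z$ is the standard coordinate of $\Sigma_j=\C\cup\{\infty\}$ and $R$ is large. Write $q_j$ and $t_j$ for $q_{a_j}$ and $t_{a_j}$.

Plumbing $\Sigma_j$ into $\mathbb P_B$ replaces a disk by the same disk, through $\zeta=q_j+t_jz/R$. Likewise, plumbing $\mathbb P_B$ into $\Sigma$ replaces a disk of $\Sigma$ by the same disk, through $w_{a_0}=t_0/(\zeta-q_0)$. Hence $\Sigma^k=\Sigma$ as a Riemann surface, and $\X_0$ is the weak limit. The coordinate of $\Sigma_j$ is related to that of $\Sigma$ by
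\[
w_{a_0}=\frac{t_0}{q_j-q_0+t_jz/R}=\frac{t_0}{q_j-q_0}-\frac{t_0t_j}{R(q_j-q_0)^2}\big(z+o(1)\big),
\]
locally uniformly in $z\in\C$. Therefore $\X_j$ is a bubble.

For the converse, we use Lemma \ref{balanced}. For a weak limit, each boundary circle of $f_k(U)$ lies in a disk of $\Sigma$, so it separates $\Sigma$. As $f_k(U)$ is connected, all the blocks are single points, and a balanced point is not a defect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ta}]
A minimal sphere without defect is a bubble by Theorem \ref{tb}, applied to any complex structure on $\Sigma$ and any $\X_0$ without defect. The same then holds for its M\"obius images.

Conversely, let $\vS$ be a bubble, and write $\psi_k^*\QQ_{\vP_k}=q_k(z)\,dz^4$. The convergence to the weak limit shows that the holomorphic functions $q_k$ are bounded on a fixed circle around $0$. By the maximum principle, they are bounded inside it. Hence
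\[
\QQ_{\vS}=\lim_{k\to\infty}\rho_k^4\,q_k(a_k+\rho_kz)\,dz^4=0 .
\]
By Lemma \ref{quartic}, $\vS$ is a M\"obius image of a minimal sphere. The boundary circles of $f_k(U)$ lie in a disk of $\Sigma$, so Lemma \ref{balanced} shows as above that this sphere has no defect.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tc}]
Assume that $\X$ is a limit in genus $g$. Let $h_B$ be the genus of the component of $\Sigma\setminus f_k(U)$ which corresponds to a block $B$. The additivity of the Euler characteristic gives
\[
g=g'+\sum_B\big(h_B+\#B-1\big).
\]
By Lemma \ref{balanced}, the blocks induce a partition of the set of defects into balanced subsets. Hence $g\ge g'+\delta(\X)$.

Conversely, assume that $g_0=g-g'-\delta(\X)\ge0$, and let $\X_0$ be a minimal surface of genus $g_0$ without defect. We apply Corollary \ref{corglue} to $\X_0$ and $\X_1=\X$. For the blocks, we take a partition of the defects of $\X$ which realises $\delta(\X)$, together with one further block made of a regular point of $\X$ and a point of $\X_0$. The graph $\Gamma$ is connected and $b_1(\Gamma)=\delta(\X)$. The plumbings therefore have genus $g$.
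\end{proof}

\begin{proof}[Proof of Theorem \ref{td}]
A non-empty balanced set of defects has at least two elements. Hence $\delta(\X)\le1$ if and only if $\X$ has at most two defects. By Theorem \ref{tc} and Lemma \ref{quartic}, it remains to show that $\QQ_{\vS}=0$ for every spherical limit $\vS$ of Willmore tori.

On a torus, $\QQ_{\vP_k}=\alpha_k^4$ for a holomorphic $1$-form $\alpha_k$. The forms $f_k^*\alpha_k$ are locally bounded, and they are holomorphic for smoothly converging complex structures. A subsequence therefore converges to a holomorphic form $\alpha$ on $S^2\setminus F$ such that $\alpha^4=\QQ_{\vS}$.

Near a point of $F$, by \eqref{branch}, the maps $\rho^{-\theta_0}(\vS(\rho z)-\vS(0))$ converge in $C^1_{\mathrm{loc}}(\C\setminus\{0\})$ to a covering of a plane as $\rho\to0$. Their total curvature on each compact annulus tends to zero, so the convergence is smooth by the $\varepsilon$-regularity theorem of \cite{riviere}. Hence $\QQ_{\vS}=o(|z|^{-4})\,dz^4$ (see also \cite{lamm}), and $\alpha=o(|z|^{-1})\,dz$. The singularities of $\alpha$ are thus removable, and $\alpha=0$ because $S^2$ carries no non-zero holomorphic $1$-form.
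\end{proof}

\begin{proof}[Proof of Corollary \ref{te}]
Let $\theta_0\ge3$ be odd, and let $j\ge1$ with $j\ne\theta_0$. On $S^2$, consider
\[
\omega=z^{-\theta_0-1}\begin{pmatrix}1&z^j\\ z^j&z^{2j}\end{pmatrix}dz .
\]
This null form is exact and has even order everywhere. It defines a minimal sphere $\X$ without defect, with an end of multiplicity $\theta_0$ at $0$. Its normal is
\[
\n=\frac{\big(2\Re z^j,\ 2\operatorname{Im}z^j,\ |z|^{2j}-1\big)}{1+|z|^{2j}} .
\]
The mean curvature of the inverted surface $\X/|\X|^2$ is, up to sign,
\[
2\langle\X,\n\rangle=\frac{4j}{\theta_0(\theta_0-j)}\,\Re\big(z^{j-\theta_0}\big)+O\big(|z|^{j-\theta_0+1}\big),
\]
and its unit normal is $\pm(0,0,1)+O(|z|)$. Its second residue at $0$ is therefore $\max\{\theta_0-j,0\}$. As $j$ ranges over $1,\dots,\theta_0-1$ and $\theta_0+1$, we obtain every $r\in\{0,\dots,\theta_0-1\}$. By Theorem \ref{tb} and M\"obius invariance, each of these surfaces is a weak limit of Willmore spheres of bounded energy.
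\end{proof}

\end{document}
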